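\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amssymb,amsthm,amsmath,mathrsfs,fullpage}

\newtheorem{teor}{Theorem}[section]
\newtheorem*{teor*}{Theorem}
\newtheorem{lemma}[teor]{Lemma}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{corol}[teor]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[teor]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathfrak{Z}}
\newcommand{\RR}{\mathfrak{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\cv}{\mathrm{cv}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\tr}{\mathrm{tr}}

\title{The integral Bernstein centre of the inner forms of $GL(n,F)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
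Let $G$ be an inner form of $GL_n$ over a $p$-adic field $F$ and let $\ell\neq p$ be a prime. We determine the centre of the category of smooth representations of $G$ over $\overline{\Z}_\ell$: on every block it is generated by the coefficients of the characteristic polynomials of Langlands parameters. Thus the Fargues--Scholze map from the spectral Bernstein centre is surjective, and the Jacquet--Langlands correspondence identifies the integral centre of $G$ with a quotient of that of $GL_n(F)$. There is no restriction on $\ell\neq p$, on the level or on the inner form.

\smallskip\noindent
\emph{Keywords:} Bernstein centre, blocks, Jacquet--Langlands correspondence, congruences, type theory.

\noindent
\emph{MSC:} 22E50, 11S37, 20C20.
\end{abstract}

\section*{Introduction}
Let $F$ be a finite extension of $\mathbb{Q}_p$, with Weil group $W_F$ and wild inertia group $P_F$. Let $D$ be a central division $F$-algebra of reduced degree $d$, and put $G=GL_m(D)$ and $n=md$. We fix a prime $\ell\neq p$, we write $\Lambda=\overline{\Z}_\ell$ and $K=\overline{\mathbb{Q}}_\ell$, and we choose an isomorphism $K\cong\mathbb{C}$. For $R=\Lambda$ or $K$, let $\ZZ_R(G)$ be the centre of the category of smooth representations of $G$ over $R$. The idempotents of $\ZZ_\Lambda(G)$ give the blocks, while the ring itself records congruences between representations modulo all powers of $\ell$.

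\smallskip
Our aim is to compute this ring. The Jacquet--Langlands and local Langlands correspondences attach to an irreducible $K$-representation $\pi$ of $G$ a semisimple representation $\phi_\pi$ of $W_F$ of dimension $n$. Let $\RR_n$ be the ring of $GL_n$-invariant functions on the $\Lambda$-scheme of $n$-dimensional Langlands parameters. Fargues and Scholze \cite[Corollary IX.0.3]{FS} construct a homomorphism
$$\Psi:\RR_n\longrightarrow\ZZ_\Lambda(G),$$
and by \cite[Theorem 1.0.3]{HKW} the element $\Psi(f)$ acts on $\pi$ by $f(\phi_\pi)$. The ring $\RR_n$ is a product of factors indexed by the restrictions $\xi$ of parameters to $P_F$, and so $\ZZ_\Lambda(G)=\prod_\xi\ZZ_\Lambda(G)_\xi$. We prove the following (theorem \ref{thm:main}).

\begin{teor*}
For every $\xi$, the $\Lambda$-algebra $\ZZ_\Lambda(G)_\xi$ is generated by the functions $\pi\mapsto\tr\wedge^i\phi_\pi(w)$ with $w\in W_F$ and $1\leq i\leq n$. Hence $\Psi$ is surjective and
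$$\ZZ_\Lambda(G)\cong\RR_n\big/\{f\,|\,f(\phi_\pi)=0\text{ for every irreducible $K$-representation $\pi$ of }G\}.$$
\end{teor*}

In particular $\ZZ_\Lambda(G)$ is a quotient of $\ZZ_\Lambda(GL_n(F))$, and it does not depend on the Hasse invariant of $D$ once $d$ is fixed (corollary \ref{cor:JL}).

\smallskip
Over $K$, Bernstein \cite{Bern} identified the centre with the ring of regular functions on supercuspidal supports, and the surjection $\ZZ_K(GL_n(F))\to\ZZ_K(G)$ is constructed in \cite{Coh}. Surjectivity over $K$ involves denominators. For instance, if a uniformizer acts by $X$ on an unramified character of $D^\times$, then the trace of Frobenius on its parameter is, up to a unit, $(1+q_F+\dots+q_F^{d-1})X$, where $q_F$ is the cardinality of the residue field. The theorem says that factors of this kind are exactly those imposed by congruences between representations of $G$.

\smallskip
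In characteristic $\ell$, the blocks of $G$ were found by Vign\'eras \cite{Vig} for $d=1$ and by S\'echerre and Stevens \cite{SS} in general. Chinello \cite{Chin} showed that each of them is equivalent to a level-$0$ block, and Dat and Fintzen \cite{DF} have obtained such a reduction for tame groups. For $d=1$ the theorem is due to Helm \cite{Hel1,Hel2} and Helm and Moss \cite{HM}, after work of Dat \cite{Dat} on supercuspidal blocks. Their proof identifies the centre with the endomorphism ring of the Gelfand--Graev representation, and the work \cite{DHKM2,GK} on quasi-split classical groups also rests on this representation. It has no counterpart when $d>1$. In that case it was known that each $\ZZ_\Lambda(G)_\xi$ is finite over $\RR_n$ \cite{DHKM1}, and that the Jacquet--Langlands correspondence is compatible with congruences modulo $\ell$ \cite{MS}. To our knowledge the centre had not been determined.

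\smallskip
We argue by comparing the covolumes of two lattices. A central element is a symmetric Laurent polynomial on each Bernstein component, and we attach a partition to each monomial. As for the Satake transform, the leading term of an integral element is an integral element of the centre of a Levi subgroup. Chinello's isomorphism of Hecke algebras turns it into an endomorphism of the Gelfand--Graev representation of a \emph{finite} general linear group, subject to some support and invariance conditions. This bounds the centre from above. The characteristic polynomials of parameters bound it from below, and when $m$ is allowed to grow they span a lattice whose covolume is given by determinants of Gauss periods. The main work is to estimate the covolume of the upper bound, especially when $\ell$ divides $d$ (proposition \ref{prop:key}). The two answers turn out to be the same sum, taken in two different orders (lemma \ref{lem:identity}).

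\smallskip
We do not determine whether every element of the centre over $\overline{\FF}_\ell$ lifts to $\Lambda$.

\smallskip
Section \ref{sec:prel} collects elementary facts on covolumes and on integral central elements. Section \ref{sec:finite} proves the estimate just mentioned and uses only commutative algebra. In section \ref{sec:pure} we relate it to $G$ by reduction to level $0$. In section \ref{sec:main} we prove the theorem and give two consequences.

\section{Preliminaries}\label{sec:prel}
We denote by $v$ the valuation of $K$ with $v(\ell)=1$, by $\mathfrak{m}$ the maximal ideal of $\Lambda$ and by $\FF$ its residue field.

\subsection{Covolumes}
A \emph{lattice} in a finite dimensional $K$-vector space is the $\Lambda$-span of a basis. Since $\Lambda$ is a valuation ring, a lattice induces lattices in all subspaces and quotients. Given a reference basis, the \emph{covolume} $\cv(L)$ of a lattice $L$ is the valuation of the determinant of a basis of $L$. If $L\subset L'$ then $[L':L]=\cv(L)-\cv(L')$ is non-negative, and it vanishes only if $L=L'$. The covolume changes sign under duality and is additive along filtrations spanned by subsets of the reference basis.

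For a graded lattice $L=\bigoplus_{r\geq0}L_r$ with $L_0=\Lambda$ we put
$$H(L)=\sum_r\mathrm{rk}(L_r)\,t^r,\qquad\cv(L)=\sum_r\cv(L_r)\,t^r.$$
The series $\cv(L)/H(L)$ is additive in tensor products. Inequalities between series are understood coefficient by coefficient. In a polynomial algebra the reference basis consists of the monomials.

\begin{lemma}\label{lem:poly}
Let $K[y_i]$ be a polynomial algebra with finitely many variables in each positive degree. Let $g_i$ be homogeneous elements whose linear parts form a basis of $\bigoplus Ky_i$, and let $V_\rho$ be the lattice spanned by the linear parts of degree $\rho$. Then $P=\Lambda[g_i]$ satisfies
$$\cv(P)=H(P)\sum_{r\geq1}t^r\sum_{\rho|r}\cv(V_\rho).$$
\end{lemma}

\begin{proof}
Filtering by the powers of the ideal $(y_i)$, we may assume that the $g_i$ are linear. Taking a triangular basis of each $V_\rho$ and filtering by a monomial order, we may assume $g_i=a_iy_i$. By additivity we are reduced to one variable, where the formula is clear.
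\end{proof}

\subsection{Orbits of roots of unity}\label{subsec:orbits}
We fix a power $q$ of $p$ and an integer $d'\geq1$, and we put $Q=q^{d'}$. Let $\mu$ be the group of roots of unity of order prime to $p$ in $K$. The letter $c$ denotes an orbit of $\chi\mapsto\chi^q$ on $\mu$, called a \emph{$q$-orbit}, and $\gamma$ denotes a $Q$-orbit. We put
$$n_c=|c|,\qquad b_c=\gcd(n_c,d'),\qquad r_c=n_c/b_c,\qquad s_c=d'/b_c.$$
Thus $c$ is the union of $b_c$ $Q$-orbits, each of size $r_c$.

\begin{lemma}\label{lem:gauss}
Let $Y$ be a finite subgroup of $\mu$ with $o$ $q$-orbits. Let $c$ run over the $q$-orbits in $Y$ and $O$ over the $q$-orbits in $\Z/|Y|\Z$, with representatives $\chi_c$ and $a_O$. Then the determinants of the matrices $\big(\sum_{\chi\in c}\chi^{a_O}\big)$ and $\big(\sum_{a\in O}\chi_c^a\big)$ have valuation $\frac{o}{2}v(|Y|)$.
\end{lemma}

\begin{proof}
Identify $Y$ with $\Z/|Y|\Z$. Each matrix represents the Fourier transform on $q$-invariant functions, whose square is $|Y|$ times a permutation matrix.
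\end{proof}

For $k,r\geq1$ we define an integer $j(k,r)$ as follows. Its valuation at a prime is that of $k$ if this is smaller than that of $d'$, and it is that of $d'r$ otherwise. For every integer $N\geq1$ we have
\begin{equation}\label{eq:j}
N\,|\,j(k,r)\iff\gcd(N,d')\,|\,k\ \text{ and }\ N\,|\,d'r.
\end{equation}
In particular $n_c\,|\,j(k,r)$ if and only if $b_c\,|\,k$ and $r_c\,|\,r$. We put
$$\kappa(k,r)=\sum_{c:\;n_c|j(k,r)}\Big(v(Q^r-1)-\tfrac12v(q^{j(k,r)}-1)\Big),\qquad
\iota(j)=\sum_{c:\;n_c|j}\Big(v(q^{js_c}-1)-\tfrac12v(q^j-1)\Big).$$

\begin{lemma}\label{lem:identity}
For every $N\geq1$ we have $\sum_{kr=N}\kappa(k,r)=\sum_{j|N}\iota(j)$.
\end{lemma}

\begin{proof}
Looking at one prime at a time, we see that $k\mapsto j(k,N/k)$ permutes the divisors of $N$. So the terms with a factor $\frac12$ have the same sum on both sides. Now fix $c$. It occurs on the left when $r=r_ci$ with $n_ci\,|\,N$. Its remaining contribution is then $v(q^{n_cs_ci}-1)$, which is its remaining contribution to $\iota(n_ci)$.
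\end{proof}

\subsection{Integral central elements}
In this paragraph $G$ is any reductive $p$-adic group. We view $\ZZ_K(G)$ as the ring of regular functions on supercuspidal supports, using normalized induction. Then $\ZZ_\Lambda(G)$ is the subring of elements that preserve $C_c^\infty(G,\Lambda)$, which we call \emph{integral}. For a Levi subgroup $M$ we denote by $z_M\in\ZZ_K(M)$ the pull-back of $z$.

\begin{lemma}\label{lem:integral}
Let $z\in\ZZ_K(G)$ be integral and supported on finitely many components.
\begin{enumerate}
\item The element $z_M$ is integral.
\item The homogeneous components of $z$ under unramified twisting are integral.
\item Suppose that $G=G_1\times G_2$ and $z=\sum z_i\otimes z_i'$, where the $z_i$ are linearly independent and every integral element of their span has coordinates in $\Lambda$. Then the $z_i'$ are integral.
\end{enumerate}
\end{lemma}

\begin{proof}
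The element $z$ preserves the representation parabolically induced from $C_c^\infty(M,\Lambda)$, and it acts there by applying $z_M$ to the values of functions. This gives the first point. As distributions, the homogeneous components of $z$ are its restrictions to the cosets of the common kernel of the unramified characters, which gives the second. Finally, $\sum(z_i'f)(g)z_i$ is integral for all $f\in C_c^\infty(G_2,\Lambda)$ and $g\in G_2$, which gives the third.
\end{proof}

\section{The lattices $Z^k_r$}\label{sec:finite}
With the notation of paragraph \ref{subsec:orbits}, we introduce in this section the lattices that will contain the leading terms of integral central elements, and we estimate their covolumes.

\subsection{The rings $R_r$}
A $Q$-stable multiset of $r$ elements of $\mu$ can be written $\mathbf{s}=\sum m_\gamma\gamma$. Let $R_r$ be the ring of functions on the finite set of such multisets that are given by symmetric Laurent polynomials in $x_1,\dots,x_r$ with coefficients in $\Lambda$. We put
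$$J(\mathbf{s})=\prod_\gamma\prod_{i=1}^{m_\gamma}\big(1-Q^{|\gamma|i}\big).$$
The following duality is familiar from the study of Gelfand--Graev representations \cite{BK,LS}.

\begin{lemma}\label{lem:dual}
The ring $R_r$ is the quotient of the ring of symmetric Laurent polynomials by the relations $f(x_1^Q,\dots,x_r^Q)=f(x_1,\dots,x_r)$. It is self-dual for the pairing $\langle f,h\rangle=\sum_{\mathbf{s}}f(\mathbf{s})h(\mathbf{s})/J(\mathbf{s})$.
\end{lemma}

\begin{proof}
Let $e_i$ be the elementary symmetric polynomials. The quotient of $\Lambda[e_1,\dots,e_r]$ by the $r$ elements $e_i(x)-e_i(x^Q)$ is finite, because their top degree forms vanish together only at the origin. Since $e_r^Q=e_r$ in it, inverting $e_r$ gives a direct factor. So the quotient in the statement is a finite flat complete intersection, and its $K$-points are the multisets $\mathbf{s}$.

Near $\mathbf{s}$ take as coordinates, for each $\chi$ in $\mathbf{s}$, the elementary symmetric functions of the $\log(x_j/\chi)$ with $x_j$ close to $\chi$. The $Q$-th power map permutes the $\chi$ and multiplies the $i$-th function by $Q^i$. Hence the Jacobian at $\mathbf{s}$ is $J(\mathbf{s})\neq0$, and the quotient is reduced and equal to $R_r$. For a finite flat complete intersection, the trace divided by the Jacobian generates the dual module \cite[Appendix]{MR}.
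\end{proof}

The \emph{shape} of $\mathbf{s}$ is the family $(m_c)$ with $m_c=\sum_{\gamma\subset c}m_\gamma$. It satisfies $\sum m_cr_c=r$. A shape is \emph{$k$-admissible} if $b_c\,|\,k$ whenever $m_c>0$.

\begin{defin}
Let $Z^k_r$ be the lattice of $K$-valued functions on the $k$-admissible shapes whose pull-back to multisets, extended by zero, belongs to $R_r$. The reference basis consists of the characteristic functions of shapes. We put $Z^k=\bigoplus_rZ^k_r$.
\end{defin}

\begin{prop}\label{prop:key}
For every $k\geq1$ we have $\cv(Z^k)\geq H(Z^k)\sum_{r\geq1}\kappa(k,r)t^r$.
\end{prop}

The proof occupies the rest of this section, and we work with dual lattices. We identify evaluation at $\mathbf{s}$ with the monomial $\delta^{\mathbf{s}}=\prod\delta_\gamma^{m_\gamma}$, where $\delta_\gamma$ is a variable of degree $|\gamma|$. The sum of multisets defines maps $R_{r+r'}\to R_r\otimes R_{r'}$, so
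$$P=\bigoplus_r\mathrm{Hom}_\Lambda(R_r,\Lambda)$$
is a subalgebra of $K[\delta_\gamma]$. The map $\chi\mapsto\chi^q$ induces an automorphism $\sF$ of $P$. Let $\DD$ be the image of $P$ under the homomorphism that sends $\delta_\gamma$, for $\gamma\subset c$, to a variable $\delta_c$ if $b_c\,|\,k$ and to $0$ otherwise. Then $\DD$ is the graded dual of $Z^k$.

\subsection{Reduction to roots of unity of $\ell$-power order}
Let $\Omega\subset\mu$ be the group of roots of unity of $\ell$-power order. A point of $\mathrm{Spec}\,R_r$ is a monic polynomial that is unchanged when its roots are raised to the $Q$-th power. Over a finite local $\Lambda$-algebra it factors uniquely according to its residual roots. The factors belonging to a $Q$-orbit $\gamma_0$ of roots of order prime to $\ell$ are determined by any one of them. After a translation, this one is an arbitrary polynomial with residual root $1$ that is fixed by the $Q^{|\gamma_0|}$-th power. Hence $P=\bigotimes_{\gamma_0}P_{\gamma_0}$, where $P_{\gamma_0}$ is the analogue of $P$ for $\Omega$ and $Q^{|\gamma_0|}$, with degrees multiplied by $|\gamma_0|$.

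The map $P\to\DD$ is $\sF$-invariant. So the $P_{\gamma_0}$ with $\gamma_0$ in a given $q$-orbit $c_0$ have the same image $\DD_{c_0}$, and $\DD=\bigotimes\DD_{c_0}$. The $q$-orbits $c$ with prime-to-$\ell$ part $c_0$ correspond to the $q^{n_{c_0}}$-orbits $c_1$ in $\Omega$, and
$$n_c=n_{c_0}|c_1|,\qquad b_c=b_{c_0}\gcd(|c_1|,s_{c_0}).$$
Thus $\DD_{c_0}=\Lambda$ unless $b_{c_0}\,|\,k$. In the latter case $\DD_{c_0}$ is the analogue of $\DD$ for $\Omega$, with $(q,d',k)$ replaced by $(q^{n_{c_0}},s_{c_0},k/b_{c_0})$ and degrees multiplied by $r_{c_0}$. By (\ref{eq:j}), the terms of $\kappa(k,r)$ indexed by these $c$ are obtained by the same substitution.

It is therefore enough to prove the proposition with $\mu$ replaced by $\Omega$. We make this replacement until the end of the section, so that $R_r$ now denotes the local factor at the multiset $r\cdot\{1\}$. Let $\Omega_r$ be the subgroup of $\Omega$ killed by $Q^r-1$, and let $Y$ be the union of the $q$-orbits with $b_c\,|\,k$. By (\ref{eq:j}) each $Y_r=Y\cap\Omega_r$ is a subgroup, hence so is $Y$. If $o_r$ is the number of $q$-orbits in $Y_r$, we have to prove
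\begin{equation}\label{eq:goal}
\cv(\DD)\leq-H(\DD)\sum_{r\geq1}o_r\Big(v(Q^r-1)-\tfrac12v(|Y_r|)\Big)t^r.
\end{equation}

\subsection{The algebra $P$}
We call \emph{critical} the sizes of the $Q$-orbits in $\Omega$. They are totally ordered by divisibility. For odd $\ell$ dividing $Q-1$, the first assertion below is known in topology \cite{Tan,HMS}. We give a direct proof, which also yields the second.

\begin{lemma}\label{lem:P}
The algebra $P$ is a polynomial algebra over $\Lambda$. Let $\rho$ be critical, let $\mathcal{M}_\rho$ be the spectrum of the subalgebra of $P\otimes\FF$ generated in degrees at most $\rho$, and put $B=\FF[x]/(x^{|\Omega_\rho|}-1)$. Then $B^\times$ and $\sF$ act on $\mathcal{M}_\rho$, and there is a surjective equivariant morphism $B\to\mathcal{M}_\rho$.
\end{lemma}

\begin{proof}
For $f\in\Lambda[x]$ put $N_r(f)=f(x_1)\cdots f(x_r)$. These elements span $R_r$, since $\FF$ is infinite. Composition with the $N_r$ therefore embeds $P\otimes\FF$ in the algebra of polynomial functions on $\FF[x]$. A $Q$-stable multiset of size at most $\rho$ lies in $\Omega_\rho$, so the elements of degree at most $\rho$ are functions on $B$. This defines $B\to\mathcal{M}_\rho$. It also defines the action of $B^\times$, because $N_r$ is multiplicative. The automorphism $\sF$ acts on $B$ by $x\mapsto x^q$.

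Let $\nu$ be the number of $Q$-orbits in $\Omega_\rho$, and let $f$ be a monic polynomial of degree $\nu-1$ with one root in each orbit other than $\{1\}$. Then $N_\rho(f)$ is supported at $\mathbf{s}=\rho\cdot\{1\}$. Writing $\gamma(\chi)$ for the $Q$-orbit of $\chi$, we have
$$v\big(N_\rho(f)(\mathbf{s})\big)=\sum_{1\neq\chi\in\Omega_\rho}\frac{\rho}{|\gamma(\chi)|}v(1-\chi)
=\sum_{i=1}^\rho\ \sum_{1\neq\chi\in\Omega_i}v(1-\chi)=\sum_{i=1}^\rho v(Q^i-1)=v(J(\mathbf{s})).$$
So $\langle N_\rho(f),1\rangle$ is a unit, and $N_\rho((x-1)^{\nu-1})\neq0$ in $R_\rho\otimes\FF$. Every element of $B$ is a unit times a power of $x-1$. Hence the common zeros in $B$ of the elements of $P_\rho$ lie in $(x-1)^\nu B$, which has codimension $\nu$.

We now argue by induction on $\rho$. Suppose that $P\otimes\FF$ is generated up to degree $\rho$ by $\nu$ homogeneous elements whose degrees are those of the $\delta_\gamma$ with $\gamma\subset\Omega_\rho$; this is clear for $\rho=1$. By the above they form a regular sequence of functions on $B$. So they are algebraically independent and $B\to\mathcal{M}_\rho$ is faithfully flat. Comparing Hilbert series with $K[\delta_\gamma]$, we see that they generate in all degrees below the next critical integer $\rho'$, and that in degree $\rho'$ we need one new generator for each orbit of size $\rho'$. Finally we lift the generators to $P$.
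\end{proof}

Let $V_\rho$ be the lattice of linear parts of the elements of $P_\rho$. We view it as a lattice of functions on the $Q$-orbits of size $\rho$. Its invariants $V_\rho^{\sF}$ are functions on the $q$-orbits with $r_c=\rho$, and we take the characteristic functions of these as reference basis.

\begin{lemma}\label{lem:V}
If $\Omega_r$ has $o$ $q$-orbits, then $\sum_{\rho|r}\cv(V_\rho^{\sF})\leq-\frac{o}{2}v(Q^r-1)$.
\end{lemma}

\begin{proof}
Let $A_r$ be the lattice of $q$-invariant functions $\lambda$ on $\Omega_r$ such that $\sum_\chi\lambda(\chi)\chi^a\in\Lambda$ for all $a\in\Z$. By Fourier inversion and lemma \ref{lem:gauss}, its covolume is $-\frac{o}{2}v(Q^r-1)$. For $\rho\,|\,r$, its elements supported in $\Omega_\rho$ form $A_\rho$. So it suffices to show that the restriction of $A_\rho$ to the $Q$-orbits of size $\rho$ lies in $V_\rho$. By lemma \ref{lem:dual}, $V_\rho$ is the restriction of $(1-Q^\rho)^{-1}R_\rho$. We are reduced to showing that every $Q$-invariant $\Lambda$-combination of the characters $\chi\mapsto\chi^a$ of $\Omega_\rho$ has the form $f(\chi,\chi^Q,\dots,\chi^{Q^{\rho-1}})$ with $f\in R_\rho$.

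For $i\,|\,\rho$ let $T_i$ be the span of the functions $\sum_{0\leq h<\rho/i}\chi^{aQ^h}$, where $a\in\Z/|\Omega_\rho|\Z$ is fixed by $Q^{\rho/i}$. We show by induction on $i$ that the elements of $T_i$ have the required form. Such an $a$ can be written $a'(Q^\rho-1)/(Q^{\rho/i}-1)$. The value of $e_i(x_1^{a'},\dots,x_\rho^{a'})$ is a sum over the subsets of $\Z/\rho\Z$ with $i$ elements. The cosets of the subgroup of order $i$ contribute the given function. Every other translation class of subsets has a stabilizer of some order $i'<i$, and contributes an element of $T_{i'}$.
\end{proof}

\subsection{The case $Y=\Omega$}
In this paragraph we prove (\ref{eq:goal}) when $Y=\Omega$, by showing that $\DD$ is a complete intersection. Let $\mathfrak{a}$ be the ideal of $P$ generated by the elements $\sF g-g$. It maps to zero in $\DD$.

\begin{lemma}\label{lem:ci}
There are homogeneous elements $f_i\in\mathfrak{a}$, forming a regular sequence in $P\otimes\FF$, such that $\DD=P/(f_i)$.
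\end{lemma}

\begin{proof}
Let $\rho$ be critical. We first show that the fixed locus of $\sF$ in $\mathcal{M}_\rho$ has dimension at most $o_\rho$. The group $B^\times$ has finitely many orbits in $B$, and each is $\sF$-stable. By lemma \ref{lem:P} the same holds in $\mathcal{M}_\rho$. On an orbit with stabilizer $S$, the fixed locus is empty or a coset of $(B^\times/S)^{\sF}$. The kernel and the cokernel of an endomorphism of a commutative algebraic group have the same dimension, so
$$\dim(B^\times/S)^{\sF}=\dim\mathrm{coker}(\sF-1\,|\,B^\times/S)\leq\dim\mathrm{coker}(\sF-1\,|\,B^\times)=\dim B^{\sF}.$$
As $\sF$ permutes the basis $(x^a)$ of $B$, the last number is $o_\rho$.

Let $g_1,\dots,g_\nu$ be the generators of $P$ of degree at most $\rho$. The elements $(\sF g_i-g_i)^{\rho/\deg g_i}$ of $\mathfrak{a}$ have degree $\rho$ and define a subset of codimension at least $\nu-o_\rho$ in $\mathcal{M}_\rho$. By prime avoidance, a regular sequence chosen in smaller degrees can be extended to length $\nu-o_\rho$ by linear combinations of them. Doing so for every $\rho$, we obtain a sequence $(f_i)$ such that $P/(f_i)\otimes\FF$ has the Hilbert series of $\DD$. The surjection $P/(f_i)\to\DD$ is then bijective.
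\end{proof}

Choose one $Q$-orbit $\gamma_c$ in each $c$. The $f_i$ and the $\delta_{\gamma_c}$ form a system of polynomial coordinates of $P\otimes K$, and we denote by $\cv'$ the covolume with respect to it. The products of the monomials in the $f_i$ with lifts of a basis of $\DD$ form a basis of $P$. Hence $\cv'(P)/H(P)=\cv(\DD)/H(\DD)$, and lemma \ref{lem:poly} gives
$$\cv(\DD)=H(\DD)\sum_{r\geq1}t^r\sum_{\rho|r}\cv'(V_\rho).$$
By lemma \ref{lem:V}, it remains to show that $\cv'(V)\leq\cv(V^{\sF})$ for $V=V_\rho$.

Put $V^0=V\cap(\sF-1)(V\otimes K)$, $\epsilon=[V:V^{\sF}\oplus V^0]$ and $\beta=\sum_{r_c=\rho}v(b_c)$. The projection to $V/V^0$ sends $\sum_{\gamma\subset c}\delta_\gamma$ to $b_c\delta_c$. So $V/V^0$ has covolume $\cv(V^{\sF})+\beta-\epsilon$ with respect to the $\delta_c$. The determinant of $\sF-1$ on $V^0$ is $\pm\prod b_c$, so $[V^0:(\sF-1)V]=\beta-\epsilon$. The linear parts of the $f_i$ of degree $\rho$ lie in $(\sF-1)V$, so the covolume of $V^0$ with respect to them is at most $\epsilon-\beta$. Adding the two contributions gives the inequality.

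\subsection{The case $Y\neq\Omega$}
If $Y=\{1\}$, lemma \ref{lem:dual} shows that $\DD_r$ is spanned by $\delta_{\{1\}}^r/\prod_{i\leq r}(1-Q^i)$, and (\ref{eq:goal}) is an equality. In this paragraph we treat the remaining case $\{1\}\neq Y\neq\Omega$, by showing that $\DD$ contains an algebra of divided powers.

The prime-to-$\ell$ part of $n_c$ is the same for all $c\neq\{1\}$. Our assumption therefore forces $v(k)<v(d')$, and then $v(n_c)<v(d')$ for $c\subset Y$. Let $e$ be the order of $Q$ modulo $\ell$. Every $Q$-orbit in $Y\setminus\{1\}$ has size $e$, and $Y$ is killed by $q^{d'e/\ell}-1$. Hence
$$\theta=(1-Q^e)/|Y|$$
satisfies $v(\theta)\geq1$. In particular $\ell^2\,|\,Q^e-1$, so $v(Q^{eN}-1)=v(Q^e-1)+v(N)$ for all $N\geq1$.

Put $y_{\{1\}}=\delta_{\{1\}}^e$ and $y_c=\delta_c$ for the other $c\subset Y$. Let $A$ be the group algebra over $\Lambda$ of the character group of $Y$. We view it as a ring of functions on $Y$ and denote by $\varepsilon$ the average over $Y$. Let $\mathbf{y}$ be the function on $Y$ equal to $y_c/\theta$ on $c$, and let $V$ be the lattice spanned by its Fourier coefficients, so that $\mathbf{y}\in A\otimes V$. By lemma \ref{lem:gauss},
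$$\cv(V)=-o_e\Big(v(Q^e-1)-\tfrac12v(|Y|)\Big).$$
Let $\Gamma(V)$ be the algebra generated by the divided powers $w^{[N]}=w^N/N!$ with $w\in V$. Then $\cv(\Gamma(V))/H(\Gamma(V))=\sum_{N\geq1}(\cv(V)-o_ev(N))t^{eN}$. The terms of (\ref{eq:goal}) with $e\nmid r$ vanish. So the covolume of $\bigoplus_{0\leq i<e}\delta_{\{1\}}^i\Gamma(V)$ is the right hand side of (\ref{eq:goal}). Since $\delta_{\{1\}}\in\DD$, the next lemma completes the proof of proposition \ref{prop:key}.

\begin{lemma}
We have $\Gamma(V)\subset\DD$.
\end{lemma}

\begin{proof}
Let $h$ be a $Q$-invariant unit of $A$. As $e$ is prime to $\ell$, we can write $h=f^e$ with $f\in A$ also $Q$-invariant. Lift $f$ to $\Lambda[x]$. By lemma \ref{lem:dual}, the series $\sum_r\sum_{\mathbf{s}}N_r(f)(\mathbf{s})\delta^{\mathbf{s}}/J(\mathbf{s})$ has its homogeneous terms in $P$. We compute its image by means of Euler's identity
$$\sum_{i\geq0}\frac{x^i}{(1-u)\cdots(1-u^i)}=\exp\sum_{i\geq1}\frac{x^i}{i(1-u^i)}.$$
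It is the product of $\exp\sum_{e\nmid i}\frac{(f(1)\delta_{\{1\}})^i}{i(1-Q^i)}$ and of
\begin{equation}\label{eq:series}
\exp\sum_{N\geq1}\beta_N\,\varepsilon\big((h\mathbf{y})^{[N]}\big),\qquad
\beta_N=\frac{\theta^{N-1}(N-1)!}{e}\cdot\frac{1-Q^e}{1-Q^{eN}}.
\end{equation}
Dwork's lemma says that a series $\exp\sum a_ix^i/i$ with $a_i\in\Z_\ell$ has coefficients in $\Z_\ell$ if $a_{\ell i}\equiv a_i$ modulo $\ell i\Z_\ell$ for all $i$. Since $Q^{\ell i}\equiv Q^i$ modulo $\ell i\Z_\ell$, the first factor is a unit of $\Lambda[[\delta_{\{1\}}]]$. Hence the homogeneous terms of (\ref{eq:series}) lie in $\DD$.

The element $\beta_1$ is a unit, and $v(\beta_N)\geq N-1-v(N)$. So these terms also lie in $\Gamma(V)$, and $\beta_N\in\mathfrak{m}$ for $N\geq2$ except possibly when $N=\ell=2$. Give $V$ degree $1$. The algebra $\Gamma(V)\otimes\FF$ is generated by the $w^{[\ell^i]}$, and $w\mapsto w^{[\ell^i]}$ is additive modulo decomposable elements. By Nakayama's lemma it suffices to obtain, modulo $\mathfrak{m}$ and decomposable elements, the $w^{[\ell^i]}$ for a set of $w$ spanning $V\otimes\FF$.

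If $\beta_2\in\mathfrak{m}$, the term of degree $\ell^i$ in (\ref{eq:series}) is congruent to $(\beta_1\varepsilon(h\mathbf{y}))^{[\ell^i]}$. The $\varepsilon(h\mathbf{y})$ span $V$, because $\mathbf{y}$ is $Q$-invariant and $e$ is a unit. Suppose now that $\ell=2$, so that $e=1$, and let $\eta$ be the character of $Y$ of order $2$. Modulo decomposable elements we have $\varepsilon((h\mathbf{y})^{[2]})\equiv\varepsilon(h\mathbf{y})^{[2]}+\varepsilon(\eta h\mathbf{y})^{[2]}$. So for $i\geq1$ the term of degree $2^i$ is congruent to $\varepsilon(uh\mathbf{y})^{[2^i]}$, where $u=1+\sqrt{\beta_2}(1+\eta)$. This $u$ is a unit of the local ring $A$, and we conclude as before.
\end{proof}

\section{Pure elements of the centre}\label{sec:pure}
In this section we put coordinates on the Bernstein components with a given wild parameter. We then use reduction to level $0$ to compare certain integral elements with the lattices $Z^k_r$.

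\subsection{Parameters with a given wild part}\label{subsec:wild}
Let $\alpha$ be an irreducible smooth representation of $P_F$ and let $W_T$ be its stabilizer in $W_F$. By \cite[\S1]{BH}, $\alpha$ extends to a representation $\widetilde\alpha$ of $W_T$, which we may take with finite image. For a representation $\phi$ of $W_F$ we put $\tau_\alpha(\phi)=\mathrm{Hom}_{P_F}(\widetilde\alpha,\phi)$. This gives an equivalence between the representations of $W_F$ whose restriction to $P_F$ is a sum of conjugates of $\alpha$ and the tame representations of $W_T$. For $w\in W_T$ we denote by $e_i(w)$ the function $\phi\mapsto\tr\big(w\,|\wedge^i\tau_\alpha(\phi)\big)$.

\begin{lemma}\label{lem:ei}
On the parameters with a fixed restriction to $P_F$, the function $e_i(w)$ is a polynomial over $\Lambda$ in the functions $\tr\wedge^j\phi(w')$ with $w'\in W_F$. In particular it defines an integral central element.
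\end{lemma}

\begin{proof}
The group $P_F$ acts through a finite $p$-group, whose algebra over $\Lambda$ is a product of matrix algebras. Choose $a\in\Lambda[P_F]$ that kills the constituents other than $\alpha$ and such that $\widetilde\alpha(aw)$ is a projector of rank one. Then $e_i(w)=\tr\wedge^i\phi(aw)$. By Amitsur's formula \cite{Ami}, the characteristic polynomial of a linear combination of matrices is expressed over $\Z$ in terms of the scalars and of the characteristic polynomials of words in these matrices. For the last assertion we apply $\Psi$.
\end{proof}

We recall two facts about the parameters of supercuspidal representations.
\begin{enumerate}
\item The supercuspidal representations of the groups $GL_m(D)$, $m\geq1$, correspond bijectively to the irreducible representations $\phi$ of $W_F$, compatibly with twisting. The semisimple parameter attached to $\phi$ is $\bigoplus_{0\leq i<s}\phi\otimes|\cdot|^{i+(1-s)/2}$, where $s=d/\gcd(d,\dim\phi)$, and its determinant gives the central character \cite[B.2]{DKV}.
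\item The restriction of $\phi$ to $P_F$ contains $\alpha$ if and only if the supercuspidal representation has a certain endo-class $\mathbf\Theta_\alpha$. A parameter field $E$ of $\mathbf\Theta_\alpha$ has the same residue degree as $T$, and $[E:F]=[T:F]\dim\alpha$. This is proved in \cite[\S6]{BH} for $D=F$, and the Jacquet--Langlands correspondence preserves endo-classes by \cite{Dot}.
\end{enumerate}

From now on $q$ is the cardinality of the residue field of $E$ and $d'=d/\gcd(d,[E:F])$. For $r\geq1$ let $G_r$ be the group $GL_m(D)$ with $md=rd'[E:F]$. Let $\ZZ_r$ be the factor of $\ZZ_K(G_r)$ on which the supercuspidal support involves only the endo-class $\mathbf\Theta_\alpha$.

Let $\sigma$ be a generator of the tame inertia group of $T$ and let $\Fr$ be a Frobenius element with $\Fr\,\sigma\,\Fr^{-1}=\sigma^q$. The irreducible tame representations of $W_T$ are the $\tau(c,X)$, on which $\sigma$ has the $q$-orbit $c$ as set of eigenvalues and $\Fr^{n_c}$ acts by $X\in K^\times$. By the facts above, the supercuspidal representations of endo-class $\mathbf\Theta_\alpha$ are the representations $\pi(c,X)$ of $G_{r_c}$ defined by
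$$\tau_\alpha(\phi_{\pi(c,X)})=\bigoplus_{0\leq i<s_c}\tau(c,q^{n_ci}X).$$
Bernstein's theorem now gives
\begin{equation}\label{eq:bernstein}
\ZZ_r=\prod_{(m_c)}\ \bigotimes_cK[X_{c,1}^{\pm1},\dots,X_{c,m_c}^{\pm1}]^{S_{m_c}},
\end{equation}
where the product is over the shapes with $\sum m_cr_c=r$. We give $X_{c,i}$ degree $n_c$. Up to a constant factor this is the grading by unramified twisting.

Put $N_0=e(E/F)d'$ and let $\varpi_F$ be a uniformizer of $F$. For a suitable sign, the action $\omega$ of $\varpi_F^{\pm1}$ is, on each component, the product of $\prod X_{c,i}^{N_0/b_c}$ with an element of $\Lambda^\times$. Indeed the exponents are read off from unramified twisting, and the parameter is bounded when all $X_{c,i}=1$.

\begin{defin}
An element $z\in\ZZ_r$ is \emph{pure of slope $k$} if $z^{N_0}\omega^{-k}$ is constant on each component.
\end{defin}

The pure elements of slope $k$ form a vector space. It has one basis vector $\prod X_{c,i}^{k/b_c}$ for each $k$-admissible shape. Up to $\Lambda^\times$, these vectors are the elements $z$ supported on one component on which $z^{N_0}\omega^{-k}\in\Lambda^\times$. We take them as reference basis.

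\subsection{Level $0$}\label{subsec:level0}
Let $D'$ be a central division $E$-algebra of reduced degree $d'$, with uniformizer $\varpi$. Put $B^\times=GL_r(D')$, let $C=GL_r(\mathcal{O}_{D'})$ and let $C^1$ be its pro-$p$-radical, so that $\mathscr{G}=C/C^1\cong GL_r(\FF_Q)$. The centre of $\mathscr{H}_K(B^\times,C^1)$ is the level-$0$ factor of $\ZZ_K(B^\times)$. We define its pure elements in the same way, with $\omega$ the action of $\varpi_F$.

Let $\psi$ be a non-degenerate character of the upper unitriangular subgroup of $\mathscr{G}$ that is invariant under $\mathrm{Gal}(\FF_Q/\FF_p)$. Its idempotent $e_\psi$ commutes with $\varpi$. The generic irreducible representations of $\mathscr{G}$ are indexed by the $Q$-stable multisets of size $r$ in $\mu$, so $e_\psi K[\mathscr{G}]e_\psi$ is the ring of functions on these multisets. Under this identification
\begin{equation}\label{eq:GG}
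e_\psi\Lambda[\mathscr{G}]e_\psi=R_r.
\end{equation}
This is proved in \cite{Hel2,HM}, and by finite group methods in \cite{Li,LS}.

\begin{lemma}\label{lem:level0}
The space of pure central elements of slope $k$ in $\mathscr{H}_K(B^\times,C^1)$ has a basis indexed by the $k$-admissible shapes, normalized as above, with the following property. If $z$ has coordinate function $a$, then $ze_\psi=\widetilde a\,\varpi^k$, where $\widetilde a\in e_\psi K[\mathscr{G}]e_\psi$ is the pull-back of $a$ to multisets, extended by zero.
\end{lemma}

\begin{proof}
We use the description of level-$0$ supercuspidal representations in \cite{GSZ}. Their inertial classes are indexed by the $q$-orbits $c$. A representation $\pi$ in the class $c$ is induced from $GL_{r_c}(\mathcal{O}_{D'})\langle\varpi^{b_c}\rangle$. Its invariants under the pro-$p$-radical are the sum of the cuspidal representations attached to the $Q$-orbits in $c$, and $\varpi$ permutes these cyclically. So $e_\psi\pi$ is a sum of $b_c$ lines, and $\varpi^{b_c}$ acts on it by a scalar $X'(\pi)$, which is a coordinate on the inertial class. The element $\varpi_F$ acts by $X'(\pi)^{N_0/b_c}$ up to a root of unity. Hence the monomials $\prod(X'_{c,i})^{k/b_c}$ form a normalized basis of the pure elements.

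Let $\Pi$ be induced from a lower triangular parabolic subgroup and from level-$0$ supercuspidal representations $\pi_1,\dots,\pi_l$. By heredity of Whittaker models for $\mathscr{G}$, evaluation at $1$ is an isomorphism $e_\psi\Pi\to\bigotimes e_\psi\pi_i$. It commutes with $\varpi$. The multisets that occur in $e_\psi\Pi$ all have the shape of $(\pi_1,\dots,\pi_l)$. If this shape is not $k$-admissible, both $z$ and $\widetilde a$ act by zero. If it is, $\varpi^k$ acts on $e_\psi\Pi$ by $\prod X'(\pi_i)^{k/b_{c_i}}$. In both cases $ze_\psi$ and $\widetilde a\varpi^k$ agree on $\Pi^{C^1}$. They therefore agree on every simple module, and so they are equal.
\end{proof}

\subsection{Arbitrary level}

\begin{prop}\label{prop:pure}
The integral pure elements of slope $k\geq1$ in $\ZZ_r$ are contained in a lattice $L^k_r$ of the space of pure elements of slope $k$ that has the same rank and covolume as $Z^k_r$.
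\end{prop}

\begin{proof}
Let $(J^1,\eta)$ be the Heisenberg representation of a maximal simple character of $G_r$ of endo-class $\mathbf\Theta_\alpha$. The centralizer of its parameter field is a group $B^\times$ as in paragraph \ref{subsec:level0}. We use two results of Chinello \cite[\S3 and \S5.2]{Chin}, with coefficients in $K$.
\begin{enumerate}
\item The sum of the blocks of $G_r$ of endo-class $\mathbf\Theta_\alpha$ is equivalent, through $\mathrm{Hom}(\mathrm{ind}_{J^1}^{G_r}\eta,-)$, to the category of modules over $\mathscr{H}_K(G_r,\eta)$. So $\ZZ_r$ is the centre of this algebra.
\item There is an algebra isomorphism $\Theta:\mathscr{H}_K(B^\times,C^1)\to\mathscr{H}_K(G_r,\eta)$. For $x\in C\langle\varpi\rangle$ it takes the characteristic function $f_x$ of $xC^1$ to a function supported on $xJ^1$.
\end{enumerate}
The operators $\widetilde\eta(x)=\Theta(f_x)(x)$ extend $\eta$ to a representation of $C\langle\varpi\rangle J^1$. After twisting $\Theta$ by an unramified character of $B^\times$, we may assume $\widetilde\eta(\varpi_F)=1$. Then $\widetilde\eta$ has finite image, so it preserves a lattice $\eta_\Lambda$. Moreover $\Theta$ sends $\omega$ to $\omega^{\pm1}$. It therefore matches the normalized pure elements of slope $\pm k$ with those of slope $k$, up to $\Lambda^\times$. The sign has no effect on admissibility.

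Let $\Theta(z)$ be integral and pure of slope $k$, and let $a$ be the coordinate function of $z$. Both $\Theta(z)$ and $\Theta(e_\psi)$ preserve $\mathrm{ind}_{J^1}^{G_r}\eta_\Lambda$, so $\Theta(ze_\psi)$ takes its values in $\mathrm{End}(\eta_\Lambda)$. By lemma \ref{lem:level0}, its value at $x\in C\varpi^{\pm k}$ is $(\widetilde a\varpi^{\pm k})(x)\,\widetilde\eta(x)$. Hence $\widetilde a\in\Lambda[\mathscr{G}]$, and $a\in Z^k_r$ by (\ref{eq:GG}). We take for $L^k_r$ the image of $Z^k_r$.
\end{proof}

\section{The surjectivity of $\RR_n\to\ZZ_\Lambda(G)$}\label{sec:main}
We keep the notation of section \ref{sec:pure}. In this section we treat all the groups $G_r$ together, and we compare the lattices $L^k_r$ with the algebra generated by the $e_i(w)$.

\subsection{The lattice $\II$}
Let $\Sy$ be the tensor product, over all $q$-orbits $c$, of the $K$-algebras of symmetric functions in infinitely many variables $X_{c,i}$ of degree $n_c$. Its graded pieces $\Sy_N$ are finite dimensional. By (\ref{eq:bernstein}), setting the superfluous variables equal to zero gives homomorphisms $\Sy\to\ZZ_r$. Our reference basis of $\Sy$ consists of the monomial symmetric functions. It spans the same lattice as the monomials in the complete symmetric functions $h_{c,i}$.

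Let $w=\sigma^a\Fr^j$ with $j\geq1$. The polynomial $\sum_ie_i(w)t^i$ is a product over the supercuspidal support, and each factor is a polynomial in $X_{c,i}$ that equals $1$ at $X_{c,i}=0$. So $e_i(w)$ comes from an element of $\Sy_{ij}$ independent of $r$, which we denote in the same way. In terms of the power sums $p_{c,i}$,
\begin{equation}\label{eq:trace}
e_1(\sigma^a\Fr^j)=\sum_{c:\;n_c|j}\Big(\sum_{\chi\in c}\chi^a\Big)\frac{q^{js_c}-1}{q^j-1}\;p_{c,j/n_c}.
\end{equation}

\begin{lemma}\label{lem:I}
There is a graded lattice $\II\subset\Sy$, generated as a $\Lambda$-algebra by some of the $e_i(w)$, such that $\cv(\II)=H(\II)\sum_{N\geq1}t^N\sum_{j|N}\iota(j)$.
\end{lemma}

\begin{proof}
Let $j\geq1$, let $O$ be a $q$-orbit in $\Z/(q^j-1)\Z$ and put $i=j/|O|$. An element $a$ of $O$ can be written $a'(q^j-1)/(q^{|O|}-1)$, and then $w=\sigma^{a'}\Fr^{|O|}$ satisfies $w^i=\sigma^a\Fr^j$. Let $\II$ be generated by the elements $g_{j,O}=e_i(w)$.

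By Newton's identities, modulo decomposable elements we have $g_{j,O}\equiv\pm\frac{|O|}{j}e_1(\sigma^a\Fr^j)$ and $p_{c,j/n_c}\equiv\frac{j}{n_c}h_{c,j/n_c}$. The integers $|O|$ are a permutation of the integers $n_c$, for $c$ with $n_c\,|\,j$. So (\ref{eq:trace}) and lemma \ref{lem:gauss} show that the linear parts of the $g_{j,O}$ span a lattice of covolume
$$\sum_{c:\;n_c|j}\Big(\tfrac12v(q^j-1)+v(q^{js_c}-1)-v(q^j-1)\Big)=\iota(j).$$
We conclude by lemma \ref{lem:poly}.
\end{proof}

\subsection{Leading terms}
We attach a partition to each monomial: a factor $X_{c,i}^{a}$ with $a\geq1$ contributes $r_c$ parts equal to $ab_c$. The size of the partition is the degree of the monomial. This gives a decomposition $\Sy_N=\bigoplus_\lambda\Sy_\lambda$ over the partitions of $N$.

If $\lambda$ has more than $r$ parts, then $\Sy_\lambda$ maps to zero in $\ZZ_r$. The sum of the $\Sy_\lambda$ with exactly $r$ parts maps isomorphically onto the subspace $\ZZ_r^+$ in which every variable has a positive exponent. If $\lambda$ has $l_k$ parts equal to $k$, then $\Sy_\lambda$ is the tensor product over $k$ of the spaces of pure elements of slope $k$ in $\ZZ_{l_k}$, compatibly with reference bases. We obtain a lattice
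$$L_\lambda=\bigotimes_kL^k_{l_k}\subset\Sy_\lambda.$$

We order the partitions of $N$ totally. A partition with fewer parts is larger, and partitions with the same number of parts are ordered lexicographically. This refines the dominance order.

\begin{lemma}\label{lem:leading}
Let $\lambda$ have $r$ parts and let $z\in\Sy_{\leq\lambda}$ have integral image in $\ZZ_r$. Then the component of $z$ in $\Sy_\lambda$ belongs to $L_\lambda$.
\end{lemma}

\begin{proof}
Let $M=\prod_kG_{l_k}$, a Levi subgroup of $G_r$. Let $z'$ be the homogeneous component of $z_M$ that has degree $kl_k$ in the $k$-th factor, for all $k$. It is integral by lemma \ref{lem:integral}. Consider a monomial of $z'$, with partition $\lambda'\leq\lambda$. The $r$ parts of $\lambda'$ are divided into groups of sizes $l_k$ with averages $k$. So $\lambda'$ dominates $\lambda$, and hence $\lambda'=\lambda$. Comparing the sums of the squares of the parts, we see that each group is constant. Therefore $z'$ is the component of $z$ in $\Sy_\lambda$, viewed as a tensor of pure elements. It lies in $L_\lambda$ by proposition \ref{prop:pure} and the third point of lemma \ref{lem:integral}.
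\end{proof}

\begin{prop}\label{prop:plus}
For every $\lambda$, the projection of $\II\cap\Sy_{\leq\lambda}$ to $\Sy_\lambda$ is $L_\lambda$. The integral elements of $\ZZ_r^+$ form a lattice in each degree, and they belong to the image of $\II$.
\end{prop}

\begin{proof}
Denote this projection by $\II_\lambda$. By lemmas \ref{lem:ei} and \ref{lem:leading} we have $\II_\lambda\subset L_\lambda$. The graded lattice $L=\bigoplus_\lambda L_\lambda$ is the tensor product over $k\geq1$ of the lattices $\bigoplus_rL^k_r$, with $L^k_r$ placed in degree $kr$. Propositions \ref{prop:key} and \ref{prop:pure}, followed by lemmas \ref{lem:identity} and \ref{lem:I}, give
$$\cv(\II)\ \geq\ \cv(L)\ \geq\ H(\II)\sum_{k,r\geq1}\kappa(k,r)t^{kr}\ =\ H(\II)\sum_{N\geq1}t^N\sum_{j|N}\iota(j)\ =\ \cv(\II).$$
Hence $\II_\lambda=L_\lambda$ for all $\lambda$.

Let $z\in\ZZ_r^+$ be integral. By lemma \ref{lem:integral} we may assume that it is homogeneous. Let $\lambda$ be the largest partition that occurs in it. By lemma \ref{lem:leading} and the first assertion, some element of $\II\cap\Sy_{\leq\lambda}$ has the same component in $\Sy_\lambda$. Its image in $\ZZ_r$ lies in $\ZZ_r^+$, because the partitions smaller than $\lambda$ have at least $r$ parts. We subtract it from $z$ and repeat. In each degree, the integral elements are thus the image of the lattice of elements of $\II$ that involve only partitions with at least $r$ parts.
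\end{proof}

\begin{teor}\label{thm:main}
Let $G=GL_m(D)$. For every $\xi$, the $\Lambda$-algebra $\ZZ_\Lambda(G)_\xi$ is generated by the functions $\pi\mapsto\tr\wedge^i\phi_\pi(w)$ with $w\in W_F$. The map $\Psi:\RR_n\to\ZZ_\Lambda(G)$ is surjective, and its kernel is the ideal of functions that vanish at all the $\phi_\pi$.
\end{teor}

\begin{proof}
Assume that the factor is non-zero, and let $\alpha$ run over representatives of the $W_F$-orbits of constituents of $\xi$. We apply paragraph \ref{subsec:wild} to each $\alpha$. There is a Levi subgroup $M=\prod_\alpha G_{r_\alpha}$ such that pull-back to $M$ identifies $\ZZ_K(G)_\xi$ with $\bigotimes_\alpha\ZZ_{r_\alpha}$.

Let $\Delta$ be the product over $\alpha$ of the determinants of $\Fr$ on $\tau_\alpha(\phi_\pi)$. By lemma \ref{lem:ei}, both $\Delta$ and $\Delta^{-1}$ lie in the algebra generated by the functions in the statement. On each component $\Delta$ is a monomial in which every variable has a positive exponent. Given $z\in\ZZ_\Lambda(G)_\xi$, we may therefore multiply it by a power of $\Delta$ and assume that it lies in $\bigotimes_\alpha\ZZ^+_{r_\alpha}$. By lemma \ref{lem:integral} and proposition \ref{prop:plus}, it is then a sum of tensor products of integral elements, and each of these is a polynomial over $\Lambda$ in the $e_i(w)$. Lemma \ref{lem:ei} gives the first assertion. Taking the product over $\xi$ gives the surjectivity. The kernel is as stated because an element of $\ZZ_K(G)$ is determined by its values on irreducible representations.
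\end{proof}

\subsection{Consequences}
The first consequence is an integral Jacquet--Langlands transfer between inner forms.

\begin{corol}\label{cor:JL}
Let $G'$ be an inner form of $GL_n(F)$ attached to a division algebra of reduced degree $d_1$, and assume that $d\,|\,d_1$. There is a unique homomorphism $\ZZ_\Lambda(G)\to\ZZ_\Lambda(G')$ compatible with semisimple parameters. It is surjective, and it is bijective if $d=d_1$.
\end{corol}

\begin{proof}
For every $N$, the integer $d/\gcd(d,N)$ divides $d_1/\gcd(d_1,N)$. By the first fact of paragraph \ref{subsec:wild}, every semisimple parameter of $G'$ is therefore a semisimple parameter of $G$, and the two sets coincide if $d=d_1$. We apply theorem \ref{thm:main} to both groups.
\end{proof}

The second describes congruences of any order between the characters of the centre.

\begin{corol}
Let $\pi$ and $\pi'$ be irreducible $K$-representations of $G$ whose parameters preserve lattices, and let $\mathfrak{b}$ be a proper ideal of $\Lambda$. Every element of $\ZZ_\Lambda(G)$ acts on $\pi$ and on $\pi'$ by scalars in $\Lambda$. These two characters of $\ZZ_\Lambda(G)$ are congruent modulo $\mathfrak{b}$ if and only if the characteristic polynomials of $\phi_\pi(w)$ and $\phi_{\pi'}(w)$ are congruent modulo $\mathfrak{b}$ for all $w\in W_F$.
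\end{corol}

\begin{proof}
If the characteristic polynomials are congruent, the two parameters have the same restriction to the pro-$p$-group $P_F$. All the assertions then follow from the description of the generators in theorem \ref{thm:main}.
\end{proof}

\begin{thebibliography}{DHKM24b}

\bibitem[Ami80]{Ami}
S.~A. Amitsur. On the characteristic polynomial of a sum of matrices. \emph{Linear and Multilinear Algebra}, 8, 1980.

\bibitem[Ber84]{Bern}
J.~Bernstein. Le ``centre'' de Bernstein (r\'edig\'e par P.~Deligne). In \emph{Repr\'esentations des groupes r\'eductifs sur un corps local}. Hermann, Paris, 1984.

\bibitem[BH14]{BH}
C.~J. Bushnell and G.~Henniart. To an effective local Langlands correspondence. \emph{Mem. Amer. Math. Soc.}, 231, 2014.

\bibitem[BK08]{BK}
C.~Bonnaf\'e and R.~Kessar. On the endomorphism algebras of modular Gelfand--Graev representations. \emph{J. Algebra}, 320, 2008.

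\bibitem[Chi17]{Chin}
G.~Chinello. Blocks of the category of smooth $\ell$-modular representations of $GL(n,F)$ and its inner forms: reduction to level-$0$. arXiv:1705.05261.

\bibitem[Coh18]{Coh}
J.~Cohen. Transfer of representations and orbital integrals for inner forms of $GL_n$. \emph{Canad. J. Math.}, 70, 2018.

\bibitem[Dat12]{Dat}
J.-F. Dat. Th\'eorie de Lubin--Tate non ab\'elienne $\ell$-enti\`ere. \emph{Duke Math. J.}, 161, 2012.

\bibitem[DF26]{DF}
J.-F. Dat and J.~Fintzen. Parametrization and reduction to depth zero of $\overline{\Z}[\frac1p]$-blocks of tame $p$-adic groups. arXiv:2602.12333.

\bibitem[DHKM24a]{DHKM1}
J.-F. Dat, D.~Helm, R.~Kurinczuk, and G.~Moss. Finiteness for Hecke algebras of $p$-adic groups. \emph{J. Amer. Math. Soc.}, 37, 2024.

\bibitem[DHKM24b]{DHKM2}
J.-F. Dat, D.~Helm, R.~Kurinczuk, and G.~Moss. Local Langlands in families: the banal case. arXiv:2406.09283.

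\bibitem[DKV84]{DKV}
P.~Deligne, D.~Kazhdan, and M.-F. Vign\'eras. Repr\'esentations des alg\`ebres centrales simples $p$-adiques. In \emph{Repr\'esentations des groupes r\'eductifs sur un corps local}. Hermann, Paris, 1984.

\bibitem[Dot22]{Dot}
A.~Dotto. The inertial Jacquet--Langlands correspondence. \emph{J. Reine Angew. Math.}, 784, 2022.

\bibitem[FS21]{FS}
L.~Fargues and P.~Scholze. Geometrization of the local Langlands correspondence. arXiv:2102.13459.

\bibitem[GK26]{GK}
J.~Girsch and R.~Kurinczuk. Langlands--Shahidi gamma factors and local transfer in families. arXiv:2610.31615.

\bibitem[GSZ01]{GSZ}
M.~Grabitz, A.~J. Silberger, and E.-W. Zink. Level zero types and Hecke algebras for local central simple algebras. \emph{J. Number Theory}, 91, 2001.

\bibitem[Hel16]{Hel1}
D.~Helm. The Bernstein center of the category of smooth $W(k)[GL_n(F)]$-modules. \emph{Forum Math. Sigma}, 4, 2016.

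\bibitem[Hel20]{Hel2}
D.~Helm. Curtis homomorphisms and the integral Bernstein center for $GL_n$. \emph{Algebra Number Theory}, 14, 2020.

\bibitem[HKW22]{HKW}
D.~Hansen, T.~Kaletha, and J.~Weinstein. On the Kottwitz conjecture for local shtuka spaces. \emph{Forum Math. Pi}, 10, 2022.

\bibitem[HM18]{HM}
D.~Helm and G.~Moss. Converse theorems and the local Langlands correspondence in families. \emph{Invent. Math.}, 214, 2018.

\bibitem[HMS]{HMS}
S.~Hutchinson, S.~Marsh, and N.~Strickland. Chromatic (co)homology of finite general linear groups. Preprint.

\bibitem[Li23]{Li}
T.-J. Li. On endomorphism algebras of Gelfand--Graev representations. \emph{Represent. Theory}, 27, 2023.

\bibitem[LS23]{LS}
T.-J. Li and J.~Shotton. On endomorphism algebras of Gelfand--Graev representations II. \emph{Bull. Lond. Math. Soc.}, 55, 2023.

\bibitem[MR70]{MR}
B.~Mazur and L.~Roberts. Local Euler characteristics. \emph{Invent. Math.}, 9, 1970.

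\bibitem[MS17]{MS}
A.~M\'inguez and V.~S\'echerre. Correspondance de Jacquet--Langlands locale et congruences modulo $\ell$. \emph{Invent. Math.}, 208, 2017.

\bibitem[SS16]{SS}
V.~S\'echerre and S.~Stevens. Block decomposition of the category of $\ell$-modular smooth representations of $GL_n(F)$ and its inner forms. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 49, 2016.

\bibitem[Tan95]{Tan}
M.~Tanabe. On Morava $K$-theories of Chevalley groups. \emph{Amer. J. Math.}, 117, 1995.

\bibitem[Vig98]{Vig}
M.-F. Vign\'eras. Induced $R$-representations of $p$-adic reductive groups. \emph{Selecta Math.}, 4, 1998.

\end{thebibliography}

\end{document}
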